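\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\DeclareMathOperator{\conv}{conv}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{Urysohn widths of the Euclidean ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Urysohn $d$-width of the $n$-dimensional unit ball equals $\sqrt{2+2/k}$, where $k=\lfloor n/(n-d)\rfloor$, whenever $k+1$ is a prime power or $d\ge n-2$. For every $k$ such that $k+1$ is not a prime power the formula fails in high dimensions. The lower bound comes from a sharp Borsuk--Ulam type theorem for maps to finite-dimensional metric spaces.
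\end{abstract}

\maketitle

\section{Introduction}

The \emph{Urysohn width} $u_d(X)$ of a compact metric space $X$ is the infimum of the numbers $\delta$ such that $X$ has a continuous map to a $d$-dimensional metric space with all fibers of diameter at most $\delta$ (see~\cite{ale1926,gro1988}). Here and below ``$d$-dimensional'' means ``of covering dimension at most $d$''. Denote by $B^n$ and $S^{n-1}$ the unit ball and the unit sphere of $\R^n$, both with the Euclidean distance. Two classical theorems give some of the widths of the ball. The first one is from~\cite{sit1958}:

\begin{thm*}[Sitnikov's theorem]
The width $u_{n-1}(B^n)$ equals $\sqrt{2+2/n}$, the edge length of the inscribed regular simplex.
\end{thm*}

The second one is a version of the Borsuk--Ulam theorem~\cite{sce1974} (see also~\cite{volsce2005}):

\begin{thm*}[Shchepin's theorem]
If $2d<n$, then every continuous map of $B^n$ to a $d$-dimensional metric space identifies two antipodal points of $S^{n-1}$. Hence $u_d(B^n)=2$.
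\end{thm*}

If the fibers are measured by the circumradius instead of the diameter, one obtains the Alexandrov width, which equals $1$ for all $d<n$. Karasev~\cite{kar2012} extended this fact to arbitrary convex bodies. For the simplex it is a particular case of his topological central point theorem for maps to $d$-dimensional metric spaces. That theorem has no arithmetic restrictions, while the Tverberg type theorem for such maps in~\cite{kar2012} is proved for prime powers only.

The Urysohn widths of the ball in the range $n/2\le d\le n-2$ have, to our knowledge, remained unknown; see~\cite{akv2012,bal2021} for discussions of this problem. It turns out that the answer depends on prime powers. Our main results are the following two theorems:

\begin{thm}
\label{width}
Let $0\le d<n$ and $k=\left\lfloor \frac{n}{n-d}\right\rfloor$. Then
\begin{equation}
\label{upper}
u_d(B^n)\le\sqrt{2+\frac 2k}.
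\end{equation}
Equality holds if $k+1$ is a prime power, and also if $d\ge n-2$. In these cases $u_d(S^{n-1})$ has the same value, provided $d\le n-2$.
\end{thm}

\begin{thm}
\label{strict}
In the same notation, suppose that $k+1$ is not a prime power and that the remainder $\ell=n-k(n-d)$ satisfies $\ell\ge 4k\sqrt{n-d}$. Then
$$
u_d(B^n)<\sqrt{2+\frac 2k}.
$$
\end{thm}

Theorem~\ref{width} determines $u_d(B^n)$ for all $d<4n/5$, and for all $d$ when $n\le 14$. For example, $u_d(B^n)=\sqrt3$ for $n/2\le d<2n/3$. It also shows that the $(N-1)$-width of the round sphere $S^N$ with its intrinsic metric is $\arccos(-1/\lceil N/2\rceil)$ for every $N\ge1$. In Theorem~\ref{strict} the remainder $\ell$ ranges from $0$ to $n-d-1$. So for fixed $k$ and large $n-d$ its hypothesis holds for all but a vanishing fraction of the remainders.

The lower bounds follow from a theorem that interpolates between those of Shchepin and Sitnikov:

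\begin{thm}
\label{bu}
Let $0\le d\le n-2$ and $rd<(r-1)n$. Assume that $r$ is a prime power or that $d=n-2$. Suppose $f:S^{n-1}\to W$ is a continuous map to a $d$-dimensional metric space. Then there exist points $x_1,\ldots,x_r\in S^{n-1}$, not necessarily distinct, such that
$$
f(x_1)=\dots=f(x_r)\quad\text{and}\quad 0\in\conv\{x_1,\ldots,x_r\}.
$$
\end{thm}

The inequality $rd<(r-1)n$ cannot be relaxed. Without the assumption $d=n-2$ the statement fails for every $r$ that is not a prime power. Both facts are explained in Section~\ref{width-sec}.

The inequality~\eqref{upper} is elementary and we do not claim it as new (compare~\cite{bal2021}). The proof of Theorem~\ref{bu} for prime powers adapts the argument of Volovikov used in~\cite[Theorem~5.2]{kar2012}. Theorem~\ref{strict} is a metric counterpart of the counterexamples to the topological Tverberg conjecture~\cite{oz1987,mw2015,bfz2019}, and it uses an equivariant map constructed in~\cite{aks2023}. In Section~\ref{convex-sec} we apply Theorem~\ref{bu} to arbitrary convex bodies.

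We do not determine the exact width when $k+1$ is not a prime power and $d\le n-3$; the first such case is $u_{12}(B^{15})$. Corollary~\ref{twosided} gives asymptotically matching bounds in all cases.

\section{Equivariant maps}

We need one fact for prime powers and one for the other integers.

Let $r=p^\alpha$ and $G=(\mathbb Z_p)^\alpha$. Identify $\{1,\ldots,r\}$ with $G$, so that $G$ acts on $r$-fold products by permuting the factors transitively. Let $EG$ be a contractible free $G$-CW complex, $BG=EG/G$, and $H_G^*(D)=H^*((EG\times D)/G)$. Cohomology and cellular chains $C_*$ are taken with coefficients in $\F_p$. The next lemma is a chain version of the standard Euler class obstruction~\cite{oz1987,vol1996}:

\begin{lem}
\label{nochain}
Let $T$ be a finite simplicial complex. Let $D\subseteq T^r$ be the union of the cells $\sigma_1\times\dots\times\sigma_r$ such that the simplices $\sigma_1,\ldots,\sigma_r$ have no common vertex. Then there is no $G$-equivariant chain map $C_*(EG)\to C_*(D)$ preserving the augmentation.
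\end{lem}

\begin{proof}
Embed $T$ in some $\R^L$ and let $V$ be the quotient of $(\R^L)^r$ by the diagonal. The representation $V$ is a sum of nontrivial irreducible representations. Their Euler classes are nonzero linear forms in the polynomial part of $H^*(BG)$, so $e(V)\ne0$. The natural map $D\to V$ is equivariant and has no zeros. Therefore $e(V)$ lies in the kernel of $H^*(BG)\to H_G^*(D)$.

If the chain map existed, the composition
$$
C_*(EG)\otimes C_*(EG)\to C_*(EG)\otimes C_*(D)\to C_*(EG)
$$
would be an augmentation preserving map between free resolutions of $\F_p$, hence an equivariant chain homotopy equivalence. Then $H^*(BG)\to H_G^*(D)$ would be injective.
\end{proof}

Denote by $\mathfrak S_j$ the symmetric group. The following is due to Avvakumov, Karasev, and Skopenkov~\cite[Theorem~2.2]{aks2023}:

\begin{lem}
\label{aks}
Suppose $j>1$ is not a prime power and $Z$ is a compact Hausdorff space with a free action of $\mathfrak S_j$. Then there is a continuous $\mathfrak S_j$-equivariant map $Z\to(\R^2)^j$ missing the diagonal $\{(a,\ldots,a):a\in\R^2\}$.
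\end{lem}

In~\cite{aks2023} the space is a simplicial complex. The version above follows because $Z$ maps equivariantly to a finite join $\mathfrak S_j*\dots*\mathfrak S_j$.

\section{Proof of Theorem~\ref{bu} for prime powers}

\begin{defn}
A subset of a Euclidean space is \emph{balanced} if its convex hull contains the origin. It is \emph{$r$-balanced} if it has a balanced subset of at most $r$ points.
\end{defn}

The first step applies to every $r$:

\begin{lem}
\label{cover}
Let $f:S^{n-1}\to W$ be a continuous map to a $d$-dimensional metric space, with no $r$-balanced fiber. Then $S^{n-1}$ has a finite open covering $\{U_i\}$ of multiplicity at most $d+1$ with no $r$-balanced member.
\end{lem}

\begin{proof}
Every $y\in f(S^{n-1})$ has a neighborhood whose preimage is not $r$-balanced. Otherwise a limit of balanced $r$-tuples would lie in $f^{-1}(y)$. Refine these neighborhoods to a finite open covering of $f(S^{n-1})$ of multiplicity at most $d+1$ and take the preimages.
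\end{proof}

Let $r=p^\alpha$ and assume that Theorem~\ref{bu} fails. We will construct a chain map forbidden by Lemma~\ref{nochain}.

A partition of unity gives a map $g$ from $S^{n-1}$ to the nerve of the covering from Lemma~\ref{cover}. Take a subdivision $T$ of the nerve so fine that the closed star of every vertex of $T$ lies in the open star of a vertex of the nerve. Then $\dim T\le d$, and the preimages of closed vertex stars of $T$ are closed sets that are not $r$-balanced.

Attach an $n$-cell to obtain $T^+=T\cup_g B^n$. Let $Y\subset (T^+)^r$ consist of the product cells such that at least one factor is a simplex of $T$, and the factors that are simplices of $T$ have no common vertex. This is a $G$-invariant subcomplex, and $Y\cap T^r$ is the complex $D$ of Lemma~\ref{nochain}.

For $R>\sqrt r$ consider the $G$-sphere
$$
\Sigma_R=\Big\{(z_1,\ldots,z_r)\in(\R^n)^r:\ \sum_i z_i=0,\ \sum_i|z_i|^2=R^2\Big\}.
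$$
Apply to every coordinate the retraction $z\mapsto z/\max\{1,|z|\}$ onto $B^n$, followed by the characteristic map of the $n$-cell. We obtain an equivariant map
\begin{equation}
\label{test}
\Sigma_R\to (B^n)^r\to (T^+)^r.
\end{equation}

For large $R$ its image lies in $Y$. Indeed, suppose the image of $(z_1,\ldots,z_r)$ is not in $Y$. Then all the points $g(z_i/|z_i|)$ with $|z_i|\ge1$ lie in the closed star of one vertex. If this happens for a sequence $R\to\infty$, we may assume that the vertex is always the same and that $z_i/R\to z_i^*$. The vectors $z_i^*$ have zero sum and are not all zero. The directions of the nonzero ones form a balanced set in the preimage of the star, which is impossible.

Fix such an $R$, put $N=rd$, and let $E$ be the $N$-skeleton of $EG$. We have $\dim\Sigma_R=(r-1)n-1\ge N$, so there is an equivariant map $E\to\Sigma_R$. Compose it with~\eqref{test}. The action on $E$ is free and the skeleta of $Y$ are invariant, so this composition is equivariantly homotopic to a cellular map $\chi:E\to Y$.

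Since $d\le n-2$, the complex $T$ has no cells of dimension $n-1$. Hence sending the $n$-cell to zero defines a chain retraction $\kappa:C_*(T^+)\to C_*(T)$. Its tensor power is equivariant and takes $C_*(Y)$ to $C_*(D)$. Thus we have an equivariant chain map preserving the augmentation,
$$
\theta=\kappa^{\otimes r}\circ\chi_\#:C_*(E)\to C_*(D).
$$

By~\eqref{test} the map $\chi$ is null-homotopic as a map to $(T^+)^r$. So $\theta$ takes every reduced $N$-cycle of $E$ to a boundary in $C_N(T^r)$. This boundary is zero because $\dim T^r\le N$. In particular, $\theta$ vanishes on the boundaries of the $(N+1)$-cells of $EG$, and it extends by zero to a chain map $C_*(EG)\to C_*(D)$. This contradicts Lemma~\ref{nochain}.

\section{The case $d=n-2$ of Theorem~\ref{bu}}

In this case no group action is needed. We construct a section of a fiberwise join, in the manner of Schwarz~\cite{sch1966}. Put $k=r-1$. For $d=n-2$ the inequality $rd<(r-1)n$ means that $d\le 2k-1$.

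Assume that the theorem fails and take the covering $\{U_i\}$ from Lemma~\ref{cover}. Let $P$ be the set of pairs $(I,C)$, where $I$ is a nonempty set of indices and $C$ is a connected component of $\bigcap_{i\in I}U_i$. Put $(I,C)\le(I',C')$ if $I\supseteq I'$ and $C\subseteq C'$. The order complex $|P|$ has dimension at most $d$.

Choose a partition of unity $\{\eta_i\}$ with closed supports in the sets $U_i$. Define $g:S^{n-1}\to|P|$ by
$$
g(x)=\sum_I |I|\,\Big(\min_{i\in I}\eta_i(x)-\max_{i\notin I}\eta_i(x)\Big)_+\cdot (I,C_I(x)).
$$
Here $C_I(x)$ is the component containing $x$, and the maximum over the empty set is zero. The sets $I$ with positive coefficients form a chain, and the coefficients sum to $1$. The component $C_I(x)$ is locally constant on a neighborhood of the support of its coefficient, so $g$ is continuous.

Every component $C$ is open in the sphere and therefore path connected. Hence the join $C^{*k}$ is $(2k-2)$-connected~\cite{mil1956}. Since $\dim|P|\le2k-1$, induction over the skeleta gives a map
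$$
|P|\to(S^{n-1})^{*k}
$$
that takes every simplex with largest vertex $(I,C)$ into $C^{*k}$. Replacing the formal convex combinations by actual ones, we obtain a map $s:|P|\to\R^n$.

For every $x$, the point $s(g(x))$ is a convex combination of $k$ points of some $U_i$ that also contains $x$. This $U_i$ is not $(k+1)$-balanced, so the segment from $x$ to $s(g(x))$ misses the origin. Therefore the inclusion $S^{n-1}\to\R^n\setminus\{0\}$ is homotopic to $s\circ g$. The map $s$ misses the origin on the whole of $|P|$ for the same reason. So the inclusion factors up to homotopy through a complex of dimension at most $n-2$, which is impossible. Theorem~\ref{bu} is proved.

\section{Proof of Theorem~\ref{width}}
\label{width-sec}

We start with the lower bound. Suppose $\sum_{i=1}^r t_ix_i=0$ is a convex combination of unit vectors. Put $\tau=\sum t_i^2$, so that $1/r\le\tau<1$. Then
$$
0=\Big|\sum_i t_ix_i\Big|^2\ge\tau+(1-\tau)\min_{i\ne j}\langle x_i,x_j\rangle,
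$$
and some inner product is at most $-1/(r-1)$. This is Jung's inequality:
\begin{equation}
\label{jung}
\operatorname{diam} A\ge\sqrt{2+\frac2{r-1}}\quad\text{for every $r$-balanced }A\subseteq S^{n-1}.
\end{equation}
The condition $rd<(r-1)n$ is equivalent to $n<r(n-d)$, that is, to $r\ge k+1$. So Theorem~\ref{bu} with $r=k+1$ gives
$$
u_d(B^n)\ge u_d(S^{n-1})\ge\sqrt{2+2/k}
$$
in all the required cases with $d\le n-2$. The case $d=n-1$ is Sitnikov's theorem.

Now we describe the map giving~\eqref{upper}. Its equality cases will be needed in the next section. Let $v_0,\ldots,v_k\in\R^k$ be unit vectors with $\langle v_i,v_j\rangle=-1/k$ for $i\neq j$. For $x\in\R^k$ let $a\ge a'$ be the two largest of the numbers $\langle x,v_0\rangle,\ldots,\langle x,v_k\rangle$, and let $a=\langle x,v_i\rangle$. Put
$$
\pi_k(x)=x-tv_i,\qquad t=\frac{k}{k+1}(a-a').
$$
This map is well defined and continuous because $t=0$ when $i$ is not unique. For $y=\pi_k(x)$ the maximum of $\langle y,v_j\rangle$ is attained at $j=i$ and at some other index. So $\pi_k$ maps $\R^k$ to a finite union of hyperplanes. Also $\langle y,v_i\rangle\ge0$ because $\sum v_j=0$, and therefore $|x|^2\ge|y|^2+t^2$.

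For two points $x=y+tv_i$ and $x'=y+t'v_j$ of one fiber we obtain
\begin{equation}
\label{block}
|x-x'|^2\le\Big(1+\frac1k\Big)(t^2+t'^2)-\frac{(t-t')^2}{k}\le\Big(1+\frac1k\Big)(|x|^2+|x'|^2).
\end{equation}
The two ends of~\eqref{block} can be equal only if $y=0$ and $t=t'$.

Put $c=n-d$ and split $\R^n$ into orthogonal blocks of dimensions $k_1,\ldots,k_c\ge k$. The product $\pi_{k_1}\times\dots\times\pi_{k_c}$ maps $B^n$ to a polyhedron of dimension $n-c=d$. Summing~\eqref{block} over the blocks shows that its fibers have diameter at most $\sqrt{2+2/k}$. This completes the proof of Theorem~\ref{width}.

\medskip
If $rd\ge(r-1)n$, then $k\ge r$. By~\eqref{jung} the restriction of this product map to the sphere has no $r$-balanced fiber, so the inequality in Theorem~\ref{bu} is sharp. In the same way Theorem~\ref{strict} gives maps with no $r$-balanced fiber and $rd<(r-1)n$ whenever $r=k+1$ is not a prime power.

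We may also apply Theorem~\ref{bu} with any prime power $r>k$. Together with the prime number theorem this gives:

\begin{cor}
\label{twosided}
Let $0\le d<n$ and let $q$ be the least prime power greater than $k=\lfloor n/(n-d)\rfloor$. Then
$$
\frac{2}{q-1}\le u_d(B^n)^2-2\le\frac2k.
$$
In particular, $u_d(B^n)^2-2=(2+o(1))\frac{n-d}{n}$ as $d/n\to1$.
\end{cor}

\section{Maps with smaller fibers when $k+1$ is not a prime power}

In this section $r=k+1$ is not a prime power. We will add a few coordinates to the product map so that its diametral pairs fall into sets that are not balanced. Then all these pairs can be shortened at once by a diffeomorphism of the ball.

\begin{lem}
\label{select}
Let $Z$ be a compact metric space, and let $\phi:Z\to\R^L$ and $w:Z\to\R^n$ be continuous. Suppose none of the sets $w(\phi^{-1}(y))$ is balanced. Then there is a continuous map $e:\phi(Z)\to\R^n$ such that $\langle e(\phi(z)),w(z)\rangle>0$ for all $z\in Z$.
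\end{lem}

\begin{proof}
For each $y\in\phi(Z)$ some vector has positive inner product with every point of $w(\phi^{-1}(y))$. By compactness the same vector works for all nearby $y$. Combine these vectors by a partition of unity.
\end{proof}

The equality cases of~\eqref{block} lead to the compact set
$$
X_m=\Big\{(\lambda_1v_{i_1},\ldots,\lambda_mv_{i_m})\in(\R^k)^m:\ \lambda_b\ge0,\ \sum_b\lambda_b^2=1,\ 0\le i_b\le k\Big\}.
$$
Let $\lambda:X_m\to\R^m$ record the lengths $(\lambda_1,\ldots,\lambda_m)$ of the blocks. We need the following arithmetic property:
\begin{equation}
\label{arith}
|x_1+\dots+x_j|\ge1\quad\text{if }\lambda(x_1)=\dots=\lambda(x_j)\text{ and $r$ does not divide $j$}.
\end{equation}
Indeed, the $b$-th block of the sum is $\lambda_b\sum_i n_iv_i$ for some integers $n_0,\ldots,n_k$ with sum $j$. These integers are not all equal, so at least $k$ pairs of them are unequal. Hence
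$$
\Big|\sum_i n_iv_i\Big|^2=\frac1k\sum_{i<i'}(n_i-n_{i'})^2\ge1,
$$
and~\eqref{arith} follows by summing over the blocks.

The main step is the next lemma:

\begin{lem}
\label{unbalance}
Let $M=\lceil\sqrt m\,\rceil$. There is a continuous map $h:X_m\to\R^{3M}$ such that no fiber of $(\lambda,h)$ is balanced.
\end{lem}

\begin{proof}
For $j=M,M-1,\ldots,0$ we construct a continuous map $h_j:X_m\to\R^{M+2(M-j)}$ with the following property:
\begin{quote}
every balanced fiber of $(\lambda,h_j)$ is a union of at most $j$ sets of diameter at most $8^{-j}$.
\end{quote}
Then $h=h_0$ is as required.

For $j=M$ consider the linear space of polynomial maps $(\R^k)^m\to\R^M$ of degree at most $M$. The $(M+1)$-tuples of distinct points of $X_m$ with a common value of $\lambda$ form a semialgebraic set of dimension at most $m-1$. By interpolation, the maps that are constant on a given tuple form a subspace of codimension $M^2\ge m$. So the union of these subspaces has positive codimension, and we choose $h_M$ outside it. Every fiber of $(\lambda,h_M)$ has at most $M$ points.

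Suppose $h_j$ is constructed and $j\ge1$. Put $\phi=(\lambda,h_j)$ and $\epsilon=8^{-j}$. Call a fiber of $\phi$ \emph{full} if it is balanced and contains $j$ points with pairwise distances at least $4\epsilon$. Both conditions pass to limits, the first one by Carath\'eodory's theorem. So the union $X'$ of the full fibers is compact.

A full fiber is a union of $j$ sets of diameter at most $\epsilon$, and each set contains exactly one of the $j$ separated points. Hence different sets are at distance at least $2\epsilon$. These sets are thus determined by the fiber, and we call them its \emph{clusters}. Let $Z$ be the set of ordered $j$-tuples of points that lie in one full fiber and have pairwise distances at least $2\epsilon$. This compact set consists exactly of the tuples with one point in each cluster.

We claim that there is a continuous map $\psi:X'\to\R^2$ such that no balanced fiber of $(\phi,\psi)$ contains a tuple from $Z$. There are two cases.

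\smallskip
\emph{Case 1: $r$ does not divide $j$.} Consider the sums $x_1+\dots+x_j$ of the tuples of $Z$ lying in a given full fiber. By~\eqref{arith} they have length at least $1$. They differ from each other by at most $j\epsilon<1$, so they do not form a balanced set. Lemma~\ref{select} gives a continuous map $e$ on $\phi(X')$ such that
$$
\langle e(\phi(x_1)),x_1+\dots+x_j\rangle>0\quad\text{for all }(x_1,\ldots,x_j)\in Z.
$$
Put $\psi(x)=\langle e(\phi(x)),x\rangle\in\R\subset\R^2$. On each fiber of $\phi$ this is the restriction of a linear function. If it is constant on a balanced subset of the fiber, the constant is zero. By the displayed inequality such a subset contains no tuple from $Z$.

\smallskip
\emph{Case 2: $r$ divides $j$.} Then $j$ is not a prime power. Identify two tuples $(x_i)$ and $(x_i')$ of $Z$ if they lie in the same fiber and $|x_i-x'_i|\le\epsilon$ for all $i$. This equivalence relation is closed, so the quotient $\bar Z$ is a compact Hausdorff space. A point of $\bar Z$ is a full fiber with an ordering of its clusters. Hence $\mathfrak S_j$ acts freely on $\bar Z$, and Lemma~\ref{aks} gives an equivariant map $(\gamma_1,\ldots,\gamma_j):\bar Z\to(\R^2)^j$ missing the diagonal.

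For $x\in X'$ choose a tuple $(x,x_2,\ldots,x_j)\in Z$ and put $\psi(x)=\gamma_1(x,x_2,\ldots,x_j)$. Two choices give points of $\bar Z$ that differ by a permutation fixing the first position, so $\psi$ is well defined. It is continuous because the first projection $Z\to X'$ is a surjection of compact Hausdorff spaces, hence a quotient map. By equivariance $\psi(x_i)=\gamma_i(x_1,\ldots,x_j)$ for all $i$. So $\psi$ is not constant on any tuple from $Z$, and the claim is proved.

\smallskip
Extend $\psi$ to $X_m$ by Tietze's theorem and put $h_{j-1}=(h_j,\psi)$. A balanced fiber $A$ of $(\lambda,h_{j-1})$ lies in a balanced fiber $A'$ of $\phi$. If $A'$ is full, then $A$ misses one of its clusters and is covered by the other $j-1$. If $A'$ is not full, take a maximal subset of $A'$ with pairwise distances at least $4\epsilon$. It has at most $j-1$ points, so $A'$ is covered by $j-1$ balls of diameter $8\epsilon=8^{-(j-1)}$. In both cases $A$ has the required property.
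\end{proof}

\begin{proof}[Proof of Theorem~\ref{strict}]
Put $c=n-d$, so that $n=kc+\ell$ and $4k\sqrt c\le\ell<c$. Since $k\ge5$, we have $\sqrt c>20$. Define
$$
s=\lfloor\ell/k\rfloor,\qquad m'=\ell-ks,\qquad m=c+s-m'.
$$
Then $n=km+(k+1)m'$ and $0<m<6c/5$. Also
$$
3\lceil\sqrt m\,\rceil\le 3.3\sqrt c+3\le4\sqrt c-1\le s.
$$
Write $\R^n=(\R^k)^m\times(\R^{k+1})^{m'}$ and regard $X_m$ as a subset of $S^{n-1}$. Take $h:X_m\to\R^s$ from Lemma~\ref{unbalance}, adding zero coordinates if necessary, and extend it continuously to $B^n$. The map
$$
F=\big((\pi_k)^m\times(\pi_{k+1})^{m'},\,h\big)
$$
takes $B^n$ to a polyhedron of dimension $n-m-m'+s=d$.

Let $Q$ be the compact set of pairs $(x,x')\in B^n\times B^n$ with $F(x)=F(x')$. By~\eqref{block} we have $|x-x'|^2\le2+2/k$ on $Q$. Let $Q_0\subseteq Q$ be the set where equality holds. For a pair in $Q_0$ both points are unit vectors, both vanish in the blocks of dimension $k+1$, and~\eqref{block} is an equality in all other blocks. So $x$ and $x'$ belong to $X_m$ and lie in one fiber of $\phi=(\lambda,h)$.

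No fiber of $\phi$ is balanced. By Lemma~\ref{select} there is a continuous map $e:X_m\to\R^n$, constant on the fibers of $\phi$, with $\langle e(x),x\rangle>0$. Consider the vector field
$$
\xi(x)=e(x)-\langle e(x),x\rangle x.
$$
For $(x,x')\in Q_0$ we have $e(x)=e(x')$, and therefore
\begin{equation}
\label{variation}
\langle\xi(x),x'\rangle+\langle x,\xi(x')\rangle=\langle e(x),x+x'\rangle\,\big(1-\langle x,x'\rangle\big)>0.
\end{equation}
(For a single finite set this is the usual first variation of the diameter, compare~\cite{katz1989}.)

Replace $e$ by a smooth compactly supported map on $\R^n$, so close to $e$ on $X_m$ that the left-hand side of~\eqref{variation} remains positive on the compact set $Q_0$. The field $\xi$ is now smooth and tangent to $S^{n-1}$, so its flow $\Phi_t$ preserves $B^n$.

By~\eqref{variation} the derivative of $|\Phi_t(x)-\Phi_t(x')|^2$ in $t$ is negative for all small $t$ and all pairs in some open neighborhood of $Q_0$ in $Q$. On the rest of $Q$ the maximum of $|x-x'|^2$ is less than $2+2/k$. Hence for a small $t>0$
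$$
\max_{(x,x')\in Q}|\Phi_t(x)-\Phi_t(x')|^2<2+\frac2k.
$$
The fibers of $F\circ\Phi_t^{-1}$ are the images of the fibers of $F$ under $\Phi_t$, so this map proves the theorem.
\end{proof}

The gap does not disappear as the dimension grows:

\begin{cor}
If $k+1$ is not a prime power and $1-\frac1k<\beta<1-\frac1{k+1}$, then
$$
\limsup_{n\to\infty}u_{\lfloor\beta n\rfloor}(B^n)<\sqrt{2+\frac2k}.
$$
\end{cor}

\begin{proof}
Fix $\beta'$ with $1-1/k<\beta'<\beta$. For a large $n_0$ and $d_0=\lfloor\beta'n_0\rfloor$ we have $d_0+1<\beta n_0$, and Theorem~\ref{strict} applies. Its proof gives a map of $S^{n_0-1}$ to a $d_0$-dimensional polyhedron with fibers of diameter at most some $\delta<\sqrt{2+2/k}$. Extend it homogeneously to a map from $\R^{n_0}$ to the infinite cone over this polyhedron. Two points of one fiber then satisfy $|x-x'|\le\delta|x|$. Take the product of $\lfloor n/n_0\rfloor$ such maps and the identity on the remaining coordinates. Its fibers in $B^n$ have diameter at most $\delta$, and for large $n$ its target has dimension at most $\beta n$.
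\end{proof}

\section{Convex bodies and the Alexandrov width}
\label{convex-sec}

According to~\cite[Theorem~6.2]{kar2012}, a continuous map from a convex body $K\subset\R^n$ to a space of smaller dimension has a fiber that does not fit in a smaller homothetic copy of $K$. Theorem~\ref{bu} shows that a few points of a fiber already have this property:

\begin{thm}
\label{convex}
Let $n$, $d$, $r$ be as in Theorem~\ref{bu}, and let $K\subset\R^n$ be a convex body. For every continuous map $f$ from $K$ to a $d$-dimensional metric space, some fiber contains a set of at most $r$ points that is not covered by any translate of $\delta K$ with $0<\delta<1$.
\end{thm}

\begin{proof}
Assume that the origin is interior to $K$, so that the support function $h_K$ is positive on $S^{n-1}$. For $z\in S^{n-1}$ let $x_R(z)$ be the point of $K$ nearest to $Rz$. It depends continuously on $z$. Comparing it with a support point in the direction $z$ gives
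$$
\langle x_R(z),z\rangle\ge h_K(z)-\frac{1}{2R}\max_{x\in K}|x|^2.
$$
Apply Theorem~\ref{bu} to $f\circ x_R$ and pass to a limit as $R\to\infty$. We obtain points $x_1,\ldots,x_r$ of one fiber and a convex combination $\sum t_iz_i=0$ of unit vectors such that $\langle x_i,z_i\rangle=h_K(z_i)$.

If all $x_i$ lie in $a+\delta K$, then $(1-\delta)h_K(z_i)\le\langle a,z_i\rangle$. Summing with the weights $t_i$ gives $\delta\ge1$.
\end{proof}

As a consequence, we find the smallest Urysohn width of a unit ball among all norms:

\begin{thm}
Let $0\le d\le n-2$ and $k=\lfloor n/(n-d)\rfloor$. Assume that $k+1$ is a prime power or that $d=n-2$. Then the unit ball $K$ of any $n$-dimensional normed space satisfies $u_d(K)\ge1+1/k$ in the metric of this norm. Equality holds for some norm.
\end{thm}

\begin{proof}
A set of at most $k+1$ points of diameter $\Delta$ lies in the ball of radius $k\Delta/(k+1)$ about its centroid. So the inequality follows from Theorem~\ref{convex}.

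For the equality, equip $\R^k$ with the norm $\|x\|=\frac12\sum_{i=0}^k|\langle x,v_i\rangle|$. Then $\|v_i\|=1$ and $\|v_i-v_j\|\le1+1/k$. In the decomposition $x=\pi_k(x)+tv_i$ we have $t\le\langle x,v_i\rangle\le\|x\|$. So two points of the unit ball in one fiber of $\pi_k$, with parameters $t\ge t'$, are at distance
$$
\|tv_i-t'v_j\|\le(t-t')+t'\Big(1+\frac1k\Big)\le1+\frac1k.
$$
Split $\R^n$ into $n-d$ blocks of dimensions at least $k$, as in Section~\ref{width-sec}, and take the maximum of the norms of this form on the blocks. The product map then has fibers of diameter at most $1+1/k$.
\end{proof}

\end{document}
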